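# Arthur parameters modulo ℓ and Ihara's lemma in higher dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Clozel, Harris and Taylor conjectured that, after localization at a non-Eisenstein maximal ideal, the irreducible submodules of the space of mod $\ell$ automorphic forms on a definite unitary group are generic. We describe these submodules at every maximal ideal, for the standard definite unitary group of rank $n$ and unramified split primes $\ell>2n$. Each submodule has a global Arthur parameter: the residual Galois representation splits as $\bigoplus_d\rho_d\otimes[d]$, and at every split place the restriction of $\rho_d$ gives the Zelevinsky segments of length $d$. Nothing is assumed about the level, the residual image or the class of $q_v$ modulo $\ell$. Ihara's lemma is the case where the residual representation is irreducible.

## Introduction

Fix a CM extension $F/F^+$ which is unramified at all finite places. Write $U_1\subset U_2\subset\cdots$ for the unitary groups of the forms $\sum x_i\bar x_i$. They are compact at infinity and quasi-split at all finite places. Fix $n\ge 2$ and a prime $\ell$ satisfying

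**(H)** $\ell>2n$, $\ell$ is unramified in $F$, and the places of $F^+$ above $\ell$ split in $F$.

Put $k=\overline{\mathbb F}_\ell$ and
$$\mathcal A_m=\mathcal C^\infty\big(U_m(F^+)\backslash U_m(\mathbb A^\infty),k\big).$$
A *split place* is a place $v\nmid\ell$ of $F$ which is split over $F^+$. It identifies the corresponding factor of $U_m(\mathbb A^\infty)$ with $GL_m(F_v)$. Let $\mathrm{Spl}$ contain one split place from each conjugate pair. The Hecke operators give a decomposition $\mathcal A_n=\bigoplus\mathcal A_n(\bar\rho)$ into generalized eigenspaces, indexed by semisimple representations $\bar\rho:G_F\to GL_n(k)$.

**Conjecture** (Ihara's lemma, after [CHT, Conjecture B]). *If $\bar\rho$ is irreducible, every irreducible $GL_n(F_v)$-submodule of $\mathcal A_n(\bar\rho)$ is generic.*

*Remark.* For $n=2$, strong approximation says more. A form which is not generic at one place is a sum of characters, so a local failure of genericity always has a global cause. In characteristic zero and any rank, the corresponding statement is the existence of Arthur parameters. Our purpose is to prove it modulo $\ell$.

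Let $\epsilon$ be the mod $\ell$ cyclotomic character, and put $[d]=1\oplus\epsilon^{-1}\oplus\cdots\oplus\epsilon^{1-d}$. An *Arthur parameter modulo $\ell$* is a family $\psi=(\rho_d)_{d\ge1}$ of continuous semisimple $k$-representations of $G_F$ with
$$\sum_d d\dim\rho_d=n,\qquad \rho_d^c\simeq\rho_d^\vee\otimes\epsilon^{d-n}.$$
At a split place $v$, attach a segment of length $d$ to each irreducible constituent of $\rho_d|_{W_v}$. The resulting multisegment defines an irreducible $k$-representation $\pi_v(\psi)$ of $GL_n(F_v)$; see §1.1. It is generic if and only if $\rho_d=0$ for all $d\geq2$.

**Theorem.** *Assume* (H). *Let $\bar\rho$ be arbitrary, let $\Sigma\subset\mathrm{Spl}$ be finite and non-empty, and let $\bigotimes_{v\in\Sigma}\pi_v$ be an irreducible submodule of $\mathcal A_n(\bar\rho)$. Then there is an Arthur parameter $\psi=(\rho_d)$ such that*
$$\bar\rho\simeq\bigoplus_d\rho_d\otimes[d]\qquad\text{and}\qquad \pi_v\simeq\pi_v(\psi)\quad\text{for all }v\in\Sigma .$$
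*Moreover $\psi$ can be chosen so that $\bigotimes_{v\in\Sigma'}\pi_v(\psi)$ embeds in $\mathcal A_n(\bar\rho)$ for every finite $\Sigma'\subset\mathrm{Spl}$.*

**Corollary.** *Assume* (H).

1. *Suppose $\bar\rho$ has no summand $\tau\oplus\tau\epsilon^{-1}$ with $\tau\neq 0$. Then every irreducible $GL_n(F_v)$-submodule of $\mathcal A_n(\bar\rho)$ is generic. In particular the conjecture holds for $U_n$.*
2. *For any $\bar\rho$ there is a finite $\Sigma_0\subset\mathrm{Spl}$ with the following property. If $\Sigma\supset\Sigma_0$, an irreducible submodule $\bigotimes_{v\in\Sigma}\pi_v$ of $\mathcal A_n(\bar\rho)$ is determined up to isomorphism by its components in $\Sigma_0$.*

*Remark.* Earlier results concern genericity. Boyer [Bo1] proved the conjecture when $\bar\rho|_{W_v}$ is multiplicity free, under further hypotheses, and pointed out that $q_v\equiv1\bmod\ell$ escapes his method. He treats quasi-banal places in [Bo2], with conditions on $\bar\rho$. Yang [Ya] treats banal places with regular semisimple Frobenius and $F_v\ne\mathbb Q_p$, at cohomologically generic ideals. These papers use Shimura varieties and work with unitary groups of division algebras, which we do not consider. For Arthur parameters over function fields in characteristic zero, see [OA].

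*Remark.* We do not decide which $\psi$ occur, nor whether the $\rho_d$ are themselves automorphic.

The proof restricts forms along $U_n\supset U_{n-1}\supset\cdots$. In characteristic zero, the effect of restriction on Arthur's $SL_2$ is described in [Ve] and [GGP]. We use the Bernstein–Zelevinsky filtration in the way of Chan and Savin [CS]. It shows that the local parameters of the restriction have a fixed part and a part which can be prescribed freely. There are then three steps.

- When the free part is very ramified, the fixed part is a global Galois representation (§2.2).
- The free part deforms freely at Taylor–Wiles places, much as periods do in the tame towers of [KN]. A dimension count shows that its size is the same at all places (§2.4). These two steps define the $\rho_d$ as virtual representations.
- A second deformation, this time of the given submodule, enlarges the monodromy group enough to show that the $\rho_d$ are true representations (§3).

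Ultraproducts are used as in [Sc], and presentations of bounded size as in [CG].

## 1. Restriction of modulo ℓ representations

In this section $v$ is a split place and $GL_m=GL_m(F_v)$. Representations are smooth over $k$, and $\nu=|\det|$. We write $P_\rho(g)$ for the characteristic polynomial of $\rho(g)$. When $g$ is understood, $P^-$ denotes the monic polynomial whose roots are those of $P$ multiplied by $\epsilon(g)^{-1}$.

### 1.1. Parameters and multisegments

The *parameter* of an irreducible representation $\pi$ of $GL_m$ is the semisimple representation of $W_v$ attached by [V3] to $\pi\otimes\nu^{(1-m)/2}$. The trivial representation has parameter $[m]$. Two irreducible representations lie in the same block exactly when their parameters agree up to unramified twists of the constituents [V2].

By [HM], each $g\in W_v$ gives a monic polynomial $P_m(g)$ of degree $m$ with coefficients in the integral Bernstein centre. On an irreducible representation, in characteristic $0$ or $\ell$, it is the characteristic polynomial of $g$ on the parameter. On a parabolically induced representation or a Jacquet module, it is the product of the suitably twisted polynomials of the Levi factors [DHKM2, §4].

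Put $X^{[i]}=\nu^{1/2}X^{(i)}$, where $X^{(i)}$ is the Bernstein–Zelevinsky derivative. These functors are exact and satisfy the Leibniz rule [V1, III.1]. The *height* $h(X)$ is the largest $i$ with $X^{[i]}\neq0$.

Let $\phi=(\phi_d)_{d\geq 1}$ be semisimple $k$-representations of $W_v$ with $\sum d\dim\phi_d=m$. An irreducible constituent $\tau$ of $\phi_d$ corresponds to a supercuspidal representation $\varrho\nu^{(1-m)/2}$. Attach to it the segment $\Delta=\{\varrho\nu^{1-d},\dots,\varrho\}$. Zelevinsky's representation $Z(\Delta)$ has a single non-zero derivative of positive order. This order is $\dim\tau$, and the derivative removes $\varrho$ from $\Delta$.

Let $I(\phi)$ be the product of all the $Z(\Delta)$, and put $\lambda_j=\sum_{d\ge j}\dim\phi_d$. Then $I(\phi)$ has a unique irreducible subquotient $Z(\phi)$ with $Z(\phi)^{[\lambda_1][\lambda_2]\cdots}\ne0$. The map $\phi\mapsto Z(\phi)$ is a bijection onto the irreducible representations of $GL_m$ ([V2, V], [MS, §9]; see also [GH]). For an Arthur parameter we set
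$$\pi_v(\psi)=Z\big((\rho_d|_{W_v}^{ss})_d\big).$$

### 1.2. The Bernstein–Zelevinsky filtration

Let $\mathcal W_i$ be the compactly induced Gelfand–Graev representation of $GL_i$. The restriction to $GL_{m-1}$ of a representation $X$ of $GL_m$ has a functorial filtration [V1, III.1]
$$0=X_{m+1}\subset X_m\subset\cdots\subset X_1=X,\qquad X_i/X_{i+1}\simeq X^{[i]}\times\mathcal W_{i-1}.$$
On the $i$-th layer we have factorizations with commuting coefficients
$$P_m(g)=R\cdot A^-,\qquad P_{m-1}(g)=A\cdot\Phi. \tag{1}$$
Here $R$ and $A$ have degrees $i$ and $m-i$ and act on $X^{[i]}$, while $\Phi$ acts on $\mathcal W_{i-1}$.

Let $\pi=Z(\phi)$ be a representation of $GL_n$. For $0\le j\le n$ put
$$\phi^{\langle j\rangle}=\bigoplus_{d>j}\phi_d\otimes[d-j],\qquad c_j=\dim\phi^{\langle j\rangle},\qquad r_j=n-j-c_j\geq 0 .$$
In the Grothendieck group,
$$\phi_d=\phi^{\langle d-1\rangle}-(1+\epsilon^{-1})\phi^{\langle d\rangle}+\epsilon^{-1}\phi^{\langle d+1\rangle}. \tag{2}$$

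**1.2.1. Lemma.**

1. *For $0\le j<n$ we have $h(\pi|_{GL_{n-j}})=n-j-c_{j+1}$.*
2. *Let $\theta_1,\dots,\theta_{n-1}$ be characters of $W_v$ whose restrictions to wild inertia do not occur in $\phi^{\langle0\rangle}$. There is a non-zero $\xi\in\pi$ with the following property. For every $j$, the parameter of each irreducible subquotient of $k[GL_{n-j}]\xi$ is the sum of $\phi^{\langle j\rangle}$ and $r_j$ unramified twists of $\theta_j$.*

*Proof.* By iteration and the Leibniz rule, $\pi|_{GL_{n-j}}$ has a filtration with layers $\pi^{[i_1]\cdots[i_j]}\times Y$, where $Y$ is a representation of $GL_{i_1+\dots+i_j-j}$. Each derivative shortens a segment of $I(\phi)$ at most once. So a non-zero layer has $\sum i_a\le n-c_j$, and in the case of equality its first factor contributes $\phi^{\langle j\rangle}$ to the parameter. One more derivative gives the upper bound in (1).

Let $Y_j$ be the irreducible generic representation of $GL_{r_j}$ which contributes $\theta_j^{\oplus r_j}$ to parameters of $GL_{n-j}$. It is a quotient of $\mathcal W_{r_j}$. Put $X(j)=\pi^{[\lambda_1]\cdots[\lambda_j]}\times Y_j\neq0$. As $\lambda_{j+1}+r_j=r_{j+1}+1$, the representation $X(j+1)$ is a subquotient of the layer of index $r_{j+1}+1$ of $X(j)$. This gives the lower bound in (1).

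Let $e_j$ be the projector onto the blocks of $GL_{n-j}$ whose parameter contains exactly $r_j$ unramified twists of $\theta_j$. These projectors commute, and $e_j$ is the identity on $X(j)$. Hence $e_1\cdots e_{n-1}\pi\neq0$. Only the layers with $\sum i_a=n-c_j$ survive $e_j$, so any non-zero vector of this space will do. ∎

### 1.3. Relations which are uniform in the place

A Zariski closed condition on polynomials *holds on $X$ to order $a$* if the $a$-th power of its ideal kills $X$.

**1.3.1. Proposition.** *Let $X$ be a representation of $GL_m$ of height at most $h$, with $2\le m\le n$, and let $g\in W_v$. The following conditions hold on $X$ to an order which depends only on $n$ and $\ell$.*

1. *$\deg\gcd(P_m,P_{m-1}^-)\ge m-h$.*
2. *Suppose that $q_v$ has order $\ell-1$ modulo $\ell$, that $g$ is a Frobenius element, that $X$ is generated by spherical vectors, and that $h(X|_{GL_{m-1}})\le h'$. Then there are factorizations*
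$$P_m=RA^-,\qquad P_{m-1}=A\Phi,\qquad A=R'A'^-,\qquad \Phi=R''\Phi'^-$$
*with $A'\Phi'\mid P_{m-2}$, $\deg R\le h$ and $\deg R'R''\le h'$, and such that $R'\mid R$ if $\deg R=h$.*

*Proof.* The conditions are closed, because multiplication of monic polynomials is a finite morphism. The number of layers is bounded, so we may argue on each layer. Part (1) follows from formula (1).

For part (2), filter twice and use the Leibniz rule. On the layer built from $X^{[i][b]}\times\mathcal W_{i-1}^{[b']}$, formula (1) gives all the factorizations, with $\deg R=i$, $\deg R'=b$ and $\deg R''=b'$. It remains to bound the nilpotence index on $X^{[h][b]}$ of a coefficient $z$ of the remainder of $R$ modulo $R'$.

Suppose first that $X=Z(\phi)$ is irreducible and that $X^{[h]}\ne0$. Then $h=\lambda_1$. On any constituent of $I(\phi)^{[h][b]}$, the polynomial $R$ is that of $\bigoplus_{d\geq 1}\phi_d$, and $R'$ divides that of $\bigoplus_{d\ge2}\phi_d$. So $z$ acts nilpotently.

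In general, $\ell$ is banal at $v$. Taking Iwahori invariants therefore identifies the principal block with the modules over an affine Hecke algebra $\mathcal H$, which depends only on $q_v\bmod\ell$. Jacquet functors become restriction to parabolic subalgebras, and $z$ becomes a polynomial in Bernstein's generators.

An irreducible representation in the principal block is generic if and only if its invariants contain the sign character of the finite Hecke algebra. Indeed, a principal series contains the sign once and has one generic constituent, whereas $I(\phi)$ does not contain the sign if some segment has length at least $2$. By exactness, a module has zero Whittaker coinvariants if and only if it has no sign vector.

Let $e_{h+1}$ be the sign idempotent of the last $h+1$ letters, taken to be $0$ if $h=m$. Let $e$ be the sign idempotent of $S_b\times S_h$ acting on the last $b+h$ letters. The representations of height at most $h$ are then the modules over $\mathcal H'=\mathcal H/(e_{h+1})$. A power of $z$ kills $X^{[h][b]}$ as soon as it kills $e\mathcal H'$.

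The module $e\mathcal H'$ is finite over the centre of the parabolic subalgebra, and $z$ vanishes on its support by the irreducible case. So some power of $z$ kills it. This power depends on $v$ only through $q_v\bmod\ell$. ∎

## 2. The height of automorphic forms

### 2.1. Hecke algebras and restriction

Let $\mathfrak Z_m$ be the polynomial $k$-algebra on the coefficients of all the $P_m(g)$, at all split places. It acts on $\mathcal A_{m'}$ for $m'\ge m$, commuting with $U_m(\mathbb A^\infty)$ and with restriction of functions.

Automorphic representations of $U_m$ have semisimple Galois representations, compatible up to semisimplification with local Langlands at all places split over $F^+$ ([La, Corollaire 5.3], [BLGGT]). In weight zero and for a fixed level at $\ell$, they become semistable over a fixed extension, with Hodge–Tate weights in $[0,m-1]$.

Consequently, for $K$ compact open, the image of $\mathfrak Z_m$ in $\mathrm{End}(\mathcal A_m^K)$ carries a continuous pseudocharacter $T_m$ of $G_F$ of dimension $m$. It is unramified where $K$ is hyperspecial, and $T_m(g^c)=\epsilon(g)^{1-m}T_m(g^{-1})$. The characteristic polynomial of $g\in W_v$ is $P_m(g)$. Identities satisfied by $T_m$ may be checked in characteristic zero.

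Weak approximation gives the following fact.

**(WA)** If $f\in\mathcal A_n$ is non-zero and $\Sigma$ is finite, then $f(g)\ne0$ for some $g$ which is trivial at $\Sigma$.

Let $\Pi\subset\mathcal A_n$ be stable under $U_n(\mathbb A^\infty)$. Write $h_v(\Pi)$ for its height at $v$, and $\mathrm{res}_m\Pi$ for its image in $\mathcal A_m$. Then
$$h_v(\mathrm{res}_m\Pi)=h(\Pi|_{GL_m(F_v)}). \tag{3}$$
Indeed, the maps $f\mapsto\mathrm{res}_m(gf)$ with $g_v=1$ are jointly injective by (WA), and they respect the filtration of §1.2.

### 2.2. Limit points and splitting

Let $(B_N)$ be a sequence of finite-dimensional local $k$-algebras carrying pseudocharacters of $G_F$. Fix a non-principal ultrafilter. The ultraproduct $B_\infty$ is a local ring, and it carries pseudocharacters of the ultrapower $G_\infty$ of $G_F$.

A *limit point* is a homomorphism from $B_\infty$ to an algebraically closed field. At a limit point, each pseudocharacter is the trace of a semisimple representation of $G_\infty$. By Chebotarev's theorem, a condition which holds to bounded order at almost all Frobenius elements of split places holds at limit points for every $g\in G_\infty$.

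The following principle is immediate.

**(N)** Consider a family of pairs $(B,y)$ with $y\in B$. Suppose that for every sequence in the family, $(y_N)$ vanishes at all limit points. Then there is an $a$ with $y^{\ell^a}=0$ for all the pairs. The same equation then holds for every element of an ideal generated by such $y$.

**2.2.1. Lemma.** *Let $\rho$ and $\sigma$ be semisimple representations of dimension at most $n$ of a group $\Gamma$ over an algebraically closed field, and let $\epsilon$ be a character. Suppose that $\deg\gcd(P_\rho(g),P_\sigma(g)^-)\ge c$ for all $g$. Let $t\in\ker(\rho\oplus\epsilon)$, and suppose that $\sigma=C\oplus D$ as a vector space, where $\dim C=c$ and $t$ acts by $1$ on $C$ and by a scalar $\zeta$ on $D$.*

1. *There is an $N_0(n)$ with the following property. If $\zeta$ has order greater than $N_0$, possibly infinite, then $C$ and $D$ are subrepresentations, $P_C(g)^-\mid P_\rho(g)$ for all $g$, and $C$ is trivial on $\ker(\rho\oplus\epsilon)$.*
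2. *Suppose $\zeta$ has infinite order. The Zariski closure $\mathcal N$ of the image of the normal closure of $t$ contains a cocharacter $z$ which commutes with $\sigma(\Gamma)$, is trivial on $C$, and has positive weights on $D$.*

*Proof.* Let $\zeta$ have infinite order. The group $\mathcal N$ is generated by the conjugates of a cocharacter $\mu$ with weights $0$ and $1$. So it is connected, and it is reductive by Clifford's theorem.

Write a multiple of $\mu$ as the product of a central cocharacter and a cocharacter of the derived group. Taking determinants, we see that the central one has positive weight on every non-trivial irreducible $\mathcal N$-submodule. The product $z$ of its finitely many $\Gamma$-conjugates has the same property and commutes with $\sigma(\Gamma)$.

The hypothesis on the gcd is closed, so it persists when $\sigma(g)$ is replaced by $z(x)\sigma(g)$. For generic $x$, only the fixed space $\sigma^{\mathcal N}\subset C$ contributes to the gcd. Hence $\sigma^{\mathcal N}=C$ and $P_C(g)^-\mid P_\rho(g)$. The unique $\mathcal N$-stable complement of $C$ is $D$. The normal subgroup $\ker(\rho\oplus\epsilon)$ acts on $C$ unipotently and semisimply, hence trivially.

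If no $N_0$ existed, an ultraproduct of counterexamples would contradict what we have just proved. ∎

### 2.3. The places above ℓ

Let $L$ be the completion of $F$ at a place above $\ell$, and fix a level at $\ell$ for $U_m$. Let $\bar\sigma=\bar C\oplus\bar D$ be a semisimple $k$-representation of $G_F$ of dimension $m$, with $\bar D$ irreducible of dimension $r$. Let $R_L^\square$ be the mod $\ell$ lifting ring of $\bar D|_{G_L}$.

**2.3.1. Lemma.** *There are an ideal $I\subset R_L^\square$ with*
$$\dim R_L^\square/I\le r^2+[L:\mathbb Q_\ell]\,r(r-1)/2$$
*and an integer $a$ with the following property. Let $B$ be a local quotient of a Hecke algebra of $U_m$ with the given level at $\ell$ and any level elsewhere. Suppose $T_m=\mathrm{tr}\,\bar C+\mathrm{tr}\,D$ for a lift $D$ of $\bar D$ to $B$. Then $I^a$ maps to zero in $B$.*

*Proof.* We work over the integers $\mathcal O$ of a large finite extension of $\mathbb Q_\ell$. Choose a topologically finitely generated closed subgroup $\mathfrak F\subset G_F$ which contains $G_L$ and has the same image under $\bar\sigma$ as $G_F$.

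The pseudodeformation ring $R^{ps}$ of $\bar\sigma|_{\mathfrak F}$ is Noetherian. The representations with the universal trace form a scheme $Y$ of finite type over $R^{ps}$. Closed $GL_m$-stable subsets of $Y$ have closed image in $\mathrm{Spec}\,R^{ps}$ [WE, §§2–3].

Let $Z\subset Y$ be the reduced closure of the orbits of all automorphic points with the given level at $\ell$. It is flat over $\mathcal O$. A $\overline{\mathbb Q}_\ell$-point of $Z$ is killed by the common annihilator in $\mathcal O[[\mathfrak F]]$ of the automorphic points. So the finite quotients of a lattice in it are subquotients of finite sums of automorphic lattices. Liu's theorem [Li] says that a lattice whose finite quotients are torsion semistable with bounded weights is semistable with the same bounds. Hence, on each irreducible component of the completion of $Z$ at $\bar\sigma$, the representation of $G_L$ factors through one of Kisin's potentially semistable rings [Ki].

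Let $A$ be the largest quotient of the mod $\ell$ lifting ring of $\bar D|_{\mathfrak F}$ over which $\mathrm{tr}\,\bar C+\mathrm{tr}\,D$ lies in the image of $Z$. Every $B$ in the statement receives a map from $A$. At each geometric point of $A$, the representation $\bar C\oplus D$ is semisimple. It therefore lies in the closure of every orbit with the same trace, and so in $Z$. Thus, over the quotient $A'$ of $A$ by a minimal prime, $(\bar C\oplus D)|_{G_L}$ factors through the special fibre of a Kisin ring.

Let $\mathcal X_m$ be the Emerton–Gee stack of $L$. We use three facts from [EG].

- The special fibre of a Kisin ring is an effective versal ring of an algebraic closed substack of $\mathcal X_m$ (§4.8).
- The diagonal of $\mathcal X_m$ is affine (§3.2).
- The stack $\mathcal X_{r,\mathrm{red}}$ is algebraic of dimension $[L:\mathbb Q_\ell]r(r-1)/2$ (Theorem 6.5.1). It therefore cuts out a quotient $R_L^\square/I$ of the stated dimension.

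By the first fact, $\bar C\oplus D$ comes from a morphism $\mathrm{Spec}\,A'\to\mathcal X_m$. The direct sum map $\mathcal X_{m-r}\times\mathcal X_r\to\mathcal X_m$ classifies involutions, so it is affine by the second fact. Our formal decomposition therefore algebraizes. So $D$ comes from a morphism $\mathrm{Spec}\,A'\to\mathcal X_r$, which factors through $\mathcal X_{r,\mathrm{red}}$.

Thus $I$ maps into the nilradical of the Noetherian ring $A$, and the lemma follows. ∎

### 2.4. Independence of the place

**2.4.1. Lemma.** *Let $w$ be a split place and $1\le r<n$. There are an $r$-dimensional $k$-representation $\tau$ of $W_w$ and a wild inertia element $t\in\ker\bar\rho$ such that*

- *$\tau(t)$ is a scalar $\zeta$ of order greater than $N_0(n)$ and $n^2$;*
- *the elements of $\tau(I_w)$ with $r$ distinct eigenvalues span $M_r(k)$.*

*Proof.* Let $p$ be the residue characteristic. Choose $E/F_w$ totally ramified of degree $r$, and $\beta\in E$ whose $r$ conjugates are linearly independent over $\mathbb Q$. Fix a non-trivial additive character $\psi_0$ of $\mathbb Q_p$. Induce a character of $E^\times$ which equals $\psi_0(p^{-a}\,\mathrm{tr}(\beta\log x))$ on a fixed neighbourhood of $1$.

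The result is monomial, and $I_w$ permutes the lines transitively. A fixed open subgroup of wild inertia acts diagonally. Any given non-trivial character of the diagonal torus is non-trivial on its image once $a$ is large. By independence of characters, this image then lies in no hypersurface of a given degree.

In each coset of the torus, the matrices with a repeated eigenvalue form a hypersurface, as $\ell>r$. This gives the second property. A twist by a sufficiently ramified character of $F_w^\times$ gives the first. ∎

**2.4.2. Theorem.** *Let $\Pi\neq0$ be a $U_n(\mathbb A^\infty)$-submodule of $\mathcal A_n$. Then $h_v(\Pi)$ is independent of the split place $v$.*

*Proof.* Let $h=h_w(\Pi)$ be the largest height, and suppose $h_v(\Pi)<h$. We may assume that $\Pi$ is generated by one vector of some $\mathcal A_n(\bar\rho)$. Then $\mathfrak Z_n$ acts on $\Pi$ through an Artinian local ring. So in 1.3.1(1) we may replace $P_n$ by $P_{\bar\rho}$. Put $r=h-1\ge1$ and $c=n-h$.

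*Step 1: the Galois representation of the free part.* Take $\tau,t,\zeta$ as in 2.4.1. The submodule $\Pi^{[h]}\times\mathcal W_r$ at $w$ meets a block of $GL_{n-1}(F_w)$ whose parameter contains $\tau$. By (WA), there is an $f\in\Pi$ in this block with $f(1)\neq0$.

Choose a maximal ideal $\mathfrak n$ of $\mathfrak Z_{n-1}$ with $(\mathrm{res}_{n-1}f)_{\mathfrak n}\ne0$, and let $\bar\sigma$ be its Galois representation. By 1.3.1(1) and 2.2.1,
$$\bar\sigma=\bar C\oplus\bar D,$$
where $\bar C$ is trivial on $\ker(\bar\rho\oplus\epsilon)$ and $\bar D|_{I_w}\simeq\tau|_{I_w}$.

Let $B$ be the algebra generated by $\mathfrak Z_{n-1}$ on a vector of $(\mathrm{res}_{n-1}\Pi)_{\mathfrak n}$ which has the same level at $\ell$ as $f$. Write $T$ for its pseudocharacter. The element $\eta=(t-\zeta)/(1-\zeta)$ is idempotent modulo $\ker T$. Let $J\subset B$ be generated by all the elements
$$T(\eta g)-\mathrm{tr}\,\bar C(g),\qquad T\big((1-\eta)g\eta g'\big).$$
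They vanish at all limit points by 2.2.1. For the first kind, note that $C$ factors through a fixed finite group, so that its traces are constants. Modulo $J$, the map $g\mapsto(1-\eta)g(1-\eta)$ is multiplicative. Hence $T=\mathrm{tr}\,\bar C+\mathrm{tr}\,D$ for a lift $D$ of $\bar D$ [BC, §1.4].

Enlarge $J$ by the images of the ideals $I$ of 2.3.1. Enlarge it also by the resultant of $P_D(g)^-$ and $P_{\bar\rho}(g)$, where $g$ is a Frobenius element at $v$. This resultant vanishes at all limit points, because $h_v(\Pi)<h$.

Let $S$ be a finite set of finite places of $F^+$ containing those below $v$ and $w$, those above $\ell$, and those where $f$ is not spherical. Both $\bar C$ and $\bar D$ inherit the conjugate self-duality of $\bar\sigma$. So $\bar D$ and $D$ extend to homomorphisms from $G_{F^+}$ to the group $\mathcal G_r$, with the same multiplier [CHT, §2.1].

At a place $x\nmid\ell$, the mod $\ell$ lifting ring has dimension $r^2$ [DHKM1, Theorem 4.1]. At $v$ its components are stable under unramified twists, so the resultant vanishes on none of them. We conclude that for $x\in S$ there are reduced quotients $R_x$ of the local lifting rings with
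$$\sum_{x\in S}\dim R_x\le r^2|S|+[F^+:\mathbb Q]\frac{r(r-1)}2-1, \tag{4}$$
through which $D$ factors after a last enlargement of $J$. By (N), there is an $a$, independent of $B$, such that $y^{\ell^a}=0$ for all $y\in J$.

*Step 2: auxiliary places.* Put $s=\dim H^1(G_{F^+,S},\mathrm{ad}\,\bar D(1))$. We claim that for each $N$ there is a set $Q$ of $s$ split places outside $S$ such that

- $q_u\equiv1\bmod\ell^N$ for $u\in Q$;
- $\bar D(\mathrm{Frob}_u)$ has $r$ distinct eigenvalues, none of which is an eigenvalue of $\bar\rho(\mathrm{Frob}_u)$;
- no non-zero class of this $H^1$ is locally trivial at all places of $Q$.

Let $M/F(\zeta_{\ell^N})$ be cut out by $\bar D$. Its Galois group contains $\tau(I_w)$, so it acts irreducibly. As $\ell\ge2r+2$, it has no $H^1$ with coefficients in $\mathrm{ad}\,\bar D$ [Th, Appendix]. Since $F\not\subset F^+(\zeta_{\ell^N})$, the module $\mathrm{ad}\,\bar D$ has no invariants over $F^+(\zeta_{\ell^N})$. So a non-zero class $\kappa$ has $\kappa(g')\neq0$ for some $g'\in G_M$.

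By 2.4.1, there is a $g_0\in I_w$ with distinct eigenvalues on $\bar D$ and with $\mathrm{tr}(\bar D(g_0)\kappa(g'))\ne0$. For $g=g_0$ or $g=g'g_0$ we get $\kappa(g)\notin(g-1)\,\mathrm{ad}\,\bar D$. This remains true for $t^ig$, since $t$ acts trivially on $\mathrm{ad}\,\bar D(1)$ and $\kappa(t)=0$. A suitable $i$ separates the eigenvalues from those of $\bar\rho(g)$. The claim follows from Chebotarev's theorem.

Let $R_Q$ be the mod $\ell$ deformation ring of $\bar D$, with values in $\mathcal G_r$, with the conditions $R_x$ at $S$ and no condition at $Q$. Framing at $S$ adds $r^2|S|$ variables $z_i$. By the Greenberg–Wiles formula, $R_Q[[z]]$ is generated over $\widehat\bigotimes R_x$ by
$$\sum_{u\in Q}h^2(F_u,\mathrm{ad}\,\bar D)-\sum_{x\mid\infty}h^0(F^+_x,\mathrm{ad}\,\bar D)\le rs-[F^+:\mathbb Q]\frac{r(r-1)}2$$
elements. Put $m=rs+r^2|S|$. By (4), $R_Q[[z]]$ is a quotient of a reduced complete local $k$-algebra $R_\infty$ of dimension less than $m$, which does not depend on $N$.

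*Step 3: freeness.* For $u\in Q$, let $K=GL_{n-1}(\mathcal O_u)$ and let $K_0\subset K$ be the parahoric subgroup of type $(c,1,\dots,1)$. Let $K_1$ be the kernel of the map $K_0\to\Delta_u=(\mathbb Z/\ell^N)^r$ given by the last $r$ diagonal entries. Let $X$ be the $GL_n(F_u)$-module generated by $f$.

On $X/X_h$, the gcd of 1.3.1(1) has degree greater than $c$. At $\mathfrak n$ it has degree at most $c$. So there is a $b\in\mathfrak Z_{n-1}\smallsetminus\mathfrak n$ with
$$bf\in X_h^K=(X^{[h]}\times\mathcal W_r)^K .$$
View $bf$ as a function on $GL_{n-1}(F_u)$, induced from a parabolic subgroup $P$. It is a sum of $K$-translates of its restriction $f_0$ to $PK_0$.

The $K_1$-invariant functions supported on $PK_0$ form a free $k[\Delta_u]$-module. This is because the restriction of $\mathcal W_r$ to $GL_r(\mathcal O_u)$ is a sum of representations induced from subgroups of pro-order prime to $\ell$. So $f_0$ is the $\Delta_u$-norm of a $K_1$-invariant vector of $X$.

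Do this successively at the places of $Q$. We obtain a vector $\varphi\in(\mathrm{res}_{n-1}\Pi)_{\mathfrak n}$ of level $K_1$ at $Q$, with the level of $f$ elsewhere, whose norm under $\Delta_Q=\prod\Delta_u$ is non-zero.

Let $B\subset B'$ be the algebras generated on $\varphi$ by $\mathfrak Z_{n-1}$ and by $\mathfrak Z_{n-1}[\Delta_Q]$. Put $B''=B'[z]/(z_i^{\ell^N})$. Let $x_1,\dots,x_m\in B''$ be the $z_i$ together with the $\delta_{u,i}-1$, where the $\delta_{u,i}$ are the generators of $\Delta_u$. Then
$$(x_1\cdots x_m)^{\ell^N-1}\neq0. \tag{5}$$

*Step 4: the contradiction.* For a suitable $\tau_u\in I_u$ we have $P_{n-1}(\tau_u)=(X-1)^c\prod_i(X-\delta_{u,i})$ over $B'$. Let $e_{u,i}\in B[\mathrm{Frob}_u]$ be the Hensel idempotents for the eigenvalues of $\bar D(\mathrm{Frob}_u)$. These are simple eigenvalues of $\bar\sigma(\mathrm{Frob}_u)$. In characteristic zero, $T(e_{u,i}\tau_u)$ is an $\ell^N$-th root of unity.

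Let $y_1,\dots,y_m$ be the $z_i$ together with the $T(e_{u,i}\tau_u)-1$. Then $y_i^{\ell^N}=0$. Modulo $J$, the $y_i$ come from $R_\infty$, and the $T(e_{u,i}\tau_u)$ have the same symmetric functions as the $\delta_{u,i}$. Hence $(x)^{b}\subset(y)^{b-mr}$ modulo $J$, for all $b\geq mr$.

Huneke's uniform Briançon–Skoda theorem [Hu, Theorem 4.13] gives a constant $b_0$ such that $\overline{\mathfrak b^{b}}\subset\mathfrak b^{b-b_0}$ for all ideals $\mathfrak b$ of $R_\infty$ and all $b\ge b_0$. Every proper ideal $\mathfrak a$ of $R_\infty$ has a reduction $\mathfrak b$ with at most $m-1$ generators. So $\mathfrak a^{(m-1)q+b_0}$ lies in the Frobenius power $\mathfrak a^{[q]}$, for every power $q$ of $\ell$.

Take $q=\ell^{N-a}$ with $N$ large. We get
$$(x_1\cdots x_m)^{q-1}\in(y_1^q,\dots,y_m^q)+JB''.$$
Raising to the power $\ell^a$ gives $(x_1\cdots x_m)^{\ell^N-\ell^a}=0$. This contradicts (5). ∎

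## 3. Global Arthur parameters

### 3.1. From eigenvalues to subrepresentations

Divisibility of $P_Y(g)$ by $P_X(g)$ for all $g$ in a group does not imply that $X$ is a summand of $Y$. The trivial and adjoint representations of $SL_2$ are an example. We need to test on a larger group.

Let $\Gamma$ be a finite group with a character $\epsilon:\Gamma\to k^\times$. Put $\Gamma^0=\ker\epsilon$, and let $\gamma\in\Gamma$ generate $\Gamma/\Gamma^0$. Let $X$ and $Y$ be semisimple $k[\Gamma]$-modules whose constituents have dimension less than $\ell$. Let $\mathcal G\subset GL(X\oplus Y)$ be generated by the elements $1+se$ with $s\ne-1$, where $e$ is an eigenprojector of an element of $\Gamma^0$ of order prime to $\ell$.

**3.1.1. Lemma.** *If $P_X(g\gamma)\mid P_Y(g\gamma)$ for all $g\in\mathcal G$, then $X$ is a direct summand of $Y$.*

*Proof.* Let $V_i$ be the distinct simple $\Gamma^0$-submodules of $X\oplus Y$. The elements of order prime to $\ell$ generate a normal subgroup of $\Gamma^0$ of $\ell$-power index. Since $\dim V_i<\ell$, the $V_i$ remain simple and distinct on this subgroup. Its image lies in $\mathcal G$. So the connected algebraic group $\mathcal G\subset\prod GL(V_i)$ is reductive.

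The traces of the $V_i$ are linearly independent on the elements of order prime to $\ell$, and these elements lie in $\mathrm{Lie}\,\mathcal G$. So the determinants map $\mathcal G$ onto $\prod\mathbb G_m$. Hence $\mathcal G$ contains all the scalars $\prod\mathbb G_m$.

Fix a simple constituent $\tau$ of $X$. On $\Gamma^0$ it is a sum $V_1\oplus\dots\oplus V_a$ of distinct modules, which $\gamma$ permutes cyclically. The simple $\Gamma$-modules containing $V_1$ are the $\tau\epsilon^i$, and they are distinguished by $\epsilon(\gamma)^{ia}$. Multiplying $V_1,\dots,V_a$ by a generic scalar, we reduce to the case where all constituents of $X$ and $Y$ have this form.

Choose $\gamma'\in\mathcal G\gamma$ normalizing a Borel pair of $\mathcal G$. It commutes with the sum $\mu$ of the positive coroots. Applying the hypothesis to $\mu(x)\gamma'$ with $x$ generic, we see that the divisibility holds on each weight space of $\mu$.

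The top weight space of $\tau\epsilon^i$ is the sum of the $a$ highest weight lines. On it, $\gamma'$ has characteristic polynomial $T^a-y\,\epsilon(\gamma)^{ia}$, with $y\neq 0$ independent of $i$. These polynomials are coprime for non-isomorphic twists. So the multiplicity of $\tau$ in $X$ is at most its multiplicity in $Y$. ∎

### 3.2. Deforming a submodule

From now on $\pi_\Sigma=\bigotimes_{v\in\Sigma}\pi_v$ is as in the main theorem, and $\Gamma$ is the image of $\bar\rho\oplus\epsilon$. Let $(g_i,\alpha_i)$ run over the pairs consisting of an element of $\Gamma^0$ of order prime to $\ell$ and an eigenvalue of $\bar\rho(g_i)$. Fix a sufficiently small level $K^\Sigma$ such that $\pi_\Sigma$ embeds in $\mathcal M=\mathcal A_n(\bar\rho)^{K^\Sigma}$.

We use the parahoric Taylor–Wiles levels of [Th, §5]. Let $u$ be a split place prime to $\Sigma$ and to the level, with $q_u\equiv1\bmod\ell^{N'}$, and with a Frobenius element $\phi_u$ mapping to $g_i$. Let $a$ be the multiplicity of $\alpha_i$. Let $K_0$ be the parahoric subgroup of type $(n-a,a)$. Let $K_1$ be the kernel of the map $K_0\to\Delta_u=\mathbb Z/\ell^{N'}$ given by the determinant of the second block.

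The Hecke operators of the second block cut out a direct summand of the $K_1$-invariants, on which the Frobenius eigenvalues of that block are congruent to $\alpha_i$. In characteristic zero, the semisimplified action of inertia on this summand is through $\Delta_u$ on that block, and is trivial on the other block.

Let $\tau_u$ generate tame inertia, with image $\delta_u\in\Delta_u$. Let $e_u$ be the Hensel idempotent for $\alpha_i$, a polynomial in $\phi_u$. On the summand we then have
$$T_n\big(x\,(\tau_u-1-(\delta_u-1)e_u)\big)=0\qquad\text{for all }x\in W_u. \tag{6}$$
The determinant of $\tau_u$ is $\delta_u^a$, so $\delta_u$ acts through $\mathfrak Z_n$.

For a finite set $Q$ of such places, let $\mathcal M_Q$ be the resulting module. Its invariants under any compact open subgroup at $\Sigma$ are free over $k[\Delta_Q]$. Moreover $\mathcal M_Q^{\Delta_Q}\simeq\mathcal M$. Indeed, the Iwahori–Hecke algebra at $u$ is $k[\mathbb Z^n\rtimes S_n]$. The group $S_n$ permutes the generalized eigenspaces transitively, and $S_{n-a}\times S_a$ is the stabilizer of the summand we have kept.

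**3.2.1. Proposition.** *For every $N$ there are such a set $Q$, an embedding $\iota:\pi_\Sigma\to\mathcal M_Q$, and places $u_i\in Q$ of type $(g_i,\alpha_i)$, such that $\prod_i(\delta_{u_i}-1)^N\iota\ne0$.*

*Proof.* The representation $\pi_\Sigma$ is finitely presented [DHKM2]. So $\mathrm{Hom}(\pi_\Sigma,\mathcal M_Q)$ is the kernel of a map $\partial:k[\Delta_Q]^{b'}\to k[\Delta_Q]^{b}$, with $b$ and $b'$ independent of $Q$.

This kernel has a non-zero invariant element, which is the norm of a primitive vector $x$. The entries $y_1,\dots,y_b$ of $\partial x$ therefore lie in the maximal ideal. The kernel contains $\mathrm{Ann}(y)\,x$. The annihilator of this submodule is the ideal $(y)$, because $k[\Delta_Q]$ is self-injective. So every element outside $(y)$ acts non-trivially on the kernel.

Take $b+1$ places of each type and let $N'\to\infty$. In the limit along the ultrafilter, the $y_j$ become $b$ power series without constant term in the variables $\delta_u-1$. A minimal prime over them has height at most $b$. So for each type it omits some variable $\delta_{u_i}-1$. No power of the product of these variables lies in the limit ideal. Hence, for suitable $N'$, its $N$-th power does not lie in $(y)$. ∎

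### 3.3. Proof of the main result

Write $\pi_v=Z(\phi_v)$, and let $\Pi\subset\mathcal A_n(\bar\rho)$ be the sum of all copies of $\pi_\Sigma$. Apply 2.4.2 to each $\mathrm{res}_{n-j}\Pi$, and use (3) and 1.2.1(1). We find that the integers $c_j$ do not depend on $v\in\Sigma$, and that
$$h(\Pi|_{GL_{n-j}(F_u)})=n-j-c_{j+1}\quad\text{for every split place }u. \tag{7}$$

*Step 1: a chain of Galois representations.* Fix $w\in\Sigma$ and an integer $N$. At each $v\in\Sigma$ choose characters $\theta_1,\dots,\theta_{n-1}$ which are non-trivial on the intersection of wild inertia with $\ker\bar\rho$. At $w$, choose them successively so that there are wild inertia elements $t_j$ satisfying
$$\bar\rho(t_j)=1,\qquad \theta_i(t_j)=1\ \ (i<j),\qquad \zeta_j:=\theta_j(t_j)\text{ has order greater than }N.$$

Let $\xi\in\pi_\Sigma$ be the tensor product of the vectors given by 1.2.1(2), and take $\iota$ as in 3.2.1. Regard $\delta=\prod_i(\delta_{u_i}-1)$ as an element of $\mathfrak Z_n$. By (WA), a translate $f$ of $\iota(\xi)$ by an element trivial at $\Sigma$ satisfies $(\delta^Nf)(1)\ne0$.

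The algebra $\mathfrak Z=\mathfrak Z_1\otimes\dots\otimes\mathfrak Z_n$ acts on $\Pi$. Consider its quotient by the ideal
$$\{z:\ (z'zf)(1)=0\text{ for all }z'\in\mathfrak Z\}.$$
Let $K_m$ be the stabilizer of $f$ in $U_m(\mathbb A^\infty)$, or a compact open subgroup of it. If $z\in\mathfrak Z_m$ kills $\mathcal A_m^{K_m}$, then $z$ lies in this ideal. Indeed, the $\mathfrak Z_{m'}$ with $m'\ge m$ preserve $K_m$-invariance, and those with $m'<m$ commute with $\mathrm{res}_m$.

So the quotient is finite-dimensional and carries all the $T_m$. Let $B_N$ be a local factor in which $\delta^N\ne0$.

Now let $N$ vary. At any limit point we obtain semisimple representations $\sigma_j$ of $G_\infty$ of dimension $n-j$. By (7) and 1.3.1(1), Lemma 2.2.1 applies to $\sigma_{j-1}$, $\sigma_j$ and $t_j$. It gives
$$\sigma_j=C_j\oplus D_j,\qquad\dim C_j=c_j,$$
together with a cocharacter $z_j$. We put $C_0=\sigma_0$ and $C_n=C_{n+1}=0$. The trace of $C_j$ is $x\mapsto T_{n-j}(\eta_jx)$, where $\eta_j=(t_j-\zeta_j)/(1-\zeta_j)$ and $\eta_0=1$. It is therefore defined over $B_\infty$.

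The description of wild inertia at $w$ in 1.2.1(2) shows that $t_j$ acts trivially on all the $C_i$. It also acts trivially on the $\sigma_i$ with $i<j$. So a closed condition relating these representations and $\sigma_j$ persists when $D_j(g)$ is multiplied by $z_j(x)$. For generic $x$, this moves the eigenvalues of $D_j(g)$ off any given finite set. We call this *moving $D_j$*.

For instance, 2.2.1 gives $P_{C_j}^-\mid P_{\sigma_{j-1}}$. Moving $D_{j-1}$, we get
$$P_{C_j}(g)^-\mid P_{C_{j-1}}(g). \tag{8}$$
In particular, every $C_j$ is trivial on $\ker(\sigma_0\oplus\epsilon)$.

*Step 2: a second divisibility.* Let $1\le j<n$, and let $g\in G_\infty$ be such that $\epsilon(g)$ has order $\ell-1$. By (7), the condition of 1.3.1(2) holds for $(P_{\sigma_{j-1}},P_{\sigma_j},P_{\sigma_{j+1}})$. Its degree bounds say that $\deg A\ge c_j$ and $\deg A'\Phi'\ge c_{j+1}$.

We have $(A'\Phi')^-\mid P_{\sigma_j}$. So, moving $D_{j+1}$, we may require $A'\Phi'=P_{C_{j+1}}$. This is again a closed condition.

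Now move $D_j$. Since $A^-\mid P_{\sigma_{j-1}}$, we get $A=P_{C_j}$, and $\Phi$ is the polynomial of the moved $D_j$. Since $\Phi'^-\mid\Phi$ and $\Phi'\mid P_{C_{j+1}}$, we get $\Phi'=1$. The degree of $R$ is now maximal, so $R'\mid R$. This says that $P_{C_j}P_{C_j}^-$ divides $P_{\sigma_{j-1}}P_{C_{j+1}}^-$. Finally, moving $D_{j-1}$ if $j>1$, we obtain
$$P_{C_j}(g)\,P_{C_j}(g)^-\ \big|\ P_{C_{j-1}}(g)\,P_{C_{j+1}}(g)^-. \tag{9}$$

*Step 3: enlarging the group.* The element $\delta$ is not nilpotent in $B_\infty$. Choose a limit point at which it is non-zero. At this point each $\delta_{u_i}$ is different from $1$. As it is congruent to $1$ modulo the maximal ideal of $B_\infty$, it has infinite order.

Fix $u=u_i$ and put $\tau'=\tau_u^\ell$. By Cayley–Hamilton, $\tau_u^{\ell^{N'+1}}$ is trivial modulo the kernel of $T_n$ over each $B_N$. So $\tau'$ commutes with $\phi_u$ on $\sigma_0$, and hence on every $C_j$. It acts semisimply, because $\ell>n$. By (6),
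$$\tau'=1+(\delta_u^\ell-1)e_u \tag{10}$$
on $\sigma_0$.

Let $\chi$ be a character of $\langle\phi_u,\tau'\rangle$ occurring in $C_j$. Apply (8) to the elements $\phi_u\tau'^b$. We find a character $\chi'$ occurring in $\sigma_0$ which agrees with $\chi$ for two values of $b$. Both $\chi(\tau')$ and $\chi'(\tau')$ lie in $\{1,\delta_u^\ell\}$, and $\delta_u$ has infinite order, so $\chi=\chi'$. Thus (10) holds on all the $C_j$.

The Zariski closure of $\langle\tau'\rangle$ on $\bigoplus C_j$ is therefore $\{1+se_u\}$. By (H), we may fix $\gamma\in G_F$ with $\epsilon(\gamma)$ of order $\ell-1$. Then (9) holds for all elements
$$(1+s_1e_{u_{i_1}})\cdots(1+s_be_{u_{i_b}})\,\gamma ,$$
where the twist $P^-$ is taken with respect to $\epsilon(\gamma)$.

This divisibility is expressed by the vanishing of polynomials in $s_1,\dots,s_b$ with coefficients in $B_\infty$. These coefficients lie in a prime ideal, hence in the maximal ideal. So the same divisibility holds at the closed point.

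*Step 4: conclusion.* At the closed point, the $C_j$ are representations $\bar C_j$ of the finite group $\Gamma$, and $\bar C_0=\bar\rho$. Each $e_{u_i}$ becomes the $\alpha_i$-eigenprojector of $g_i$. By (8), these are all the eigenprojectors of the $g_i$ on the $\bar C_j$. Lemma 3.1.1 now shows that
$$\rho_d:=\bar C_{d-1}-(1+\epsilon^{-1})\bar C_d+\epsilon^{-1}\bar C_{d+1}$$
is a true representation for $1\le d<n$. For $d=n$ it equals $\bar C_{n-1}$. The sum $\sum_d\rho_d\otimes[d]$ telescopes to $\bar C_0=\bar\rho$.

For almost all $N$ in the sense of the ultrafilter, $\bar C_j$ is a summand of the residual representation $\bar\sigma_j$ over $B_N$. Let $v\in\Sigma$. By 1.2.1(2), $\bar\sigma_j|_{W_v}^{ss}$ is the sum of $\phi_v^{\langle j\rangle}$ and unramified twists of $\theta_j$. These twists do not factor through $\Gamma$. Comparing dimensions, we get
$$\bar C_j|_{W_v}^{ss}=\phi_v^{\langle j\rangle}.$$
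By (2), $\rho_d|_{W_v}^{ss}=\phi_{v,d}$.

The same argument shows that $\bar C_j$ is the largest summand of $\bar\sigma_j$ which factors through $\Gamma$. So it inherits the relation $\bar C_j^c\simeq\bar C_j^\vee\epsilon^{1-n+j}$. This gives $\rho_d^c\simeq\rho_d^\vee\epsilon^{d-n}$. Thus $\psi=(\rho_d)$ is an Arthur parameter, and $\pi_v\simeq\pi_v(\psi)$ for all $v\in\Sigma$.

It remains to prove the last assertion. Let $\Sigma'\supset\Sigma$ be finite. Finitely generated admissible representations have finite length [V1, II.5], so $\Pi$ contains an irreducible submodule for the places of $\Sigma'$. By what we have proved, there is a parameter for $\bar\rho$ which gives $\pi_\Sigma$ at $\Sigma$ and whose representation at $\Sigma'$ embeds in $\mathcal A_n(\bar\rho)$. The set of such parameters is finite, and it decreases as $\Sigma'$ grows. So these sets have a common element. ∎

### 3.4. Ihara's lemma

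We deduce the corollary. If $\rho_d\ne0$ for some $d\ge2$, then $\rho_d\oplus\rho_d\epsilon^{-1}$ is a summand of $\bar\rho$. This proves (1).

For (2), choose $\Sigma_0$ among the places where $\bar\rho$ is unramified, so that the Frobenius elements at $\Sigma_0$ and at the conjugate places meet every conjugacy class of $\Gamma$. The components $\pi_v$ for $v\in\Sigma_0$, together with conjugate self-duality, determine the characteristic polynomials of each $\rho_d$ on $\Gamma$. So they determine $\psi$, and hence all the other components. ∎

## References

[BC] J. Bellaïche, G. Chenevier, *Families of Galois representations and Selmer groups*, Astérisque 324 (2009).

[BLGGT] T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, Local-global compatibility for $l=p$, II, *Ann. Sci. ENS* 47 (2014).

[Bo1] P. Boyer, Ihara's lemma and level rising in higher dimension, arXiv:1511.00144.

[Bo2] P. Boyer, Ihara's lemma and integral modularity lifting in higher rank, arXiv:2304.11351.

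[CG] F. Calegari, D. Geraghty, Modularity lifting beyond the Taylor–Wiles method, *Invent. Math.* 211 (2018).

[CHT] L. Clozel, M. Harris, R. Taylor, Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations, *Publ. Math. IHÉS* 108 (2008).

[CS] K. Y. Chan, G. Savin, A vanishing Ext-branching theorem for $(GL_{n+1}(F),GL_n(F))$, *Duke Math. J.* 170 (2021).

[DHKM1] J.-F. Dat, D. Helm, R. Kurinczuk, G. Moss, Moduli of Langlands parameters, *J. Eur. Math. Soc.* 27 (2025).

[DHKM2] J.-F. Dat, D. Helm, R. Kurinczuk, G. Moss, Finiteness for Hecke algebras of $p$-adic groups, *J. Amer. Math. Soc.* 37 (2024).

[EG] M. Emerton, T. Gee, *Moduli stacks of étale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts*, Ann. of Math. Studies 215 (2023).

[GGP] W. T. Gan, B. Gross, D. Prasad, Branching laws for classical groups: the non-tempered case, *Compos. Math.* 156 (2020).

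[GH] J. Girsch, D. Helm, On families of degenerate representations of $GL_n(F)$, arXiv:2504.02098.

[HM] D. Helm, G. Moss, Converse theorems and the local Langlands correspondence in families, *Invent. Math.* 214 (2018).

[Hu] C. Huneke, Uniform bounds in Noetherian rings, *Invent. Math.* 107 (1992).

[Ki] M. Kisin, Potentially semi-stable deformation rings, *J. Amer. Math. Soc.* 21 (2008).

[KN] D. Kriz, A. Nordentoft, Horizontal $p$-adic $L$-functions, preprint (2023).

[La] J.-P. Labesse, Changement de base CM et séries discrètes, in *On the stabilization of the trace formula*, International Press (2011).

[Li] T. Liu, Torsion $p$-adic Galois representations and a conjecture of Fontaine, *Ann. Sci. ENS* 40 (2007).

[MS] A. Mínguez, V. Sécherre, Représentations lisses modulo $\ell$ de $GL_m(D)$, *Duke Math. J.* 163 (2014).

[OA] OpenAI, Global Arthur enhancements of cuspidal excursion parameters, preprint (2026).

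[Sc] P. Scholze, On the $p$-adic cohomology of the Lubin–Tate tower, *Ann. Sci. ENS* 51 (2018).

[Th] J. Thorne, On the automorphy of $l$-adic Galois representations with small residual image, with an appendix by R. Guralnick, F. Herzig, R. Taylor and J. Thorne, *J. Inst. Math. Jussieu* 11 (2012).

[V1] M.-F. Vignéras, *Représentations $l$-modulaires d'un groupe réductif $p$-adique avec $l\ne p$*, Birkhäuser (1996).

[V2] M.-F. Vignéras, Induced $R$-representations of $p$-adic reductive groups, *Selecta Math.* 4 (1998).

[V3] M.-F. Vignéras, Correspondance de Langlands semi-simple pour $GL(n,F)$ modulo $\ell\neq p$, *Invent. Math.* 144 (2001).

[Ve] A. Venkatesh, The Burger–Sarnak method and operations on the unitary dual of $GL(n)$, *Represent. Theory* 9 (2005).

[WE] C. Wang-Erickson, Algebraic families of Galois representations and potentially semi-stable pseudodeformation rings, *Math. Ann.* 371 (2018).

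[Ya] X. Yang, On Ihara's lemma for definite unitary groups, arXiv:2504.07504.
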